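\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\WW}{\mathbb W}
\newcommand{\XX}{\mathbb X}
\newcommand{\YY}{\mathbb Y}
\newcommand{\p}{\mathfrak p}
\newcommand{\pb}{\bar{\mathfrak p}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fF}{\mathfrak F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
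\newcommand{\sd}{\mathsf d}
\newcommand{\sh}{\mathsf h}
\newcommand{\sy}{\mathsf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[Non-vanishing of almost all central $\mathrm U(n)$ $L$-values]
{Non-vanishing of almost all central $\mathrm U(n)$ $L$-values in the level and weight aspects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the standard $L$-functions of automorphic forms on a definite unitary group $\U(n)$, for any $n\geq1$. The level runs through the powers of an odd split prime, the weight runs through the polynomial representations, and either or both may grow. We prove that $100\%$ of the forms with root number $+1$ have non-zero central value, with a power saving bound for the tempered exceptions. No harmonic weights occur. The proof realizes the theta kernel as a $p$-adic measure and combines the integrality of Iwasawa ranks with a second moment over anticyclotomic twists.
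\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In a natural family of $L$-functions, the central value is expected to vanish almost never, unless the root number forces it to \cite{KS}. The usual unconditional approach is mollification. It gives a positive proportion of non-zero values, and this proportion is limited by the length of the mollifier.

For newforms on $\GL_2$, positive proportions were obtained by Kowalski--Michel \cite{KM} and Iwaniec--Sarnak \cite{IS}. For $\GL_3$, Huang--Liu--Xu \cite{HLX} treated the spectral aspect, and Wang--Wang \cite{WW} recently reached the harmonic proportion $1/2-\eps$ at prime level. The latter paper leaves open both the removal of the harmonic weight and a hybrid theorem in which the level and the archimedean parameter grow together.

The full proportion is known for some families of small degree, where arithmetic supplements or replaces the moment method. Greenberg \cite{Gr} and Rohrlich \cite{Ro} treated Hecke characters of imaginary quadratic fields, in the weight aspect and in anticyclotomic towers respectively. Hsieh \cite{Hs} treated anticyclotomic twists of a fixed form on $\GL_2$ under local hypotheses. Xue \cite{Xue} recently obtained proportion one for level one eigenforms in the weight aspect, using the Shimura lift modulo $2$.

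We prove a density one theorem in every degree, for conjugate self-dual $L$-functions over an imaginary quadratic field. It has no harmonic weights and is uniform in the level and the weight. We know of no earlier density one theorem for a self-dual family of general automorphic forms in rank $n\geq3$. The main results are in \S\,\ref{ss:family}, and the underlying statement on theta lifts is in \S\,\ref{ss:introtheta}.

\subsection{The family and the non-vanishing theorem}\label{ss:family}
Let $E\subset\C$ be an imaginary quadratic field with quadratic character $\eta$. Give $V=E^n$ a positive definite Hermitian form, and put
\[
G=\U(V),\qquad d=n^2 .
\]
Fix a unitary Hecke character $\chi$ of $E$ with $\chi|_{\A^\times}=\eta^n$ and $\chi_\infty(z)=(z/|z|)^n$. For an automorphic representation $\pi$ of $G(\A)$, let $L(s,\pi\times\chi)$ be the complete standard $L$-function \cite{LR,Ya}. It has degree $n$ over $E$, and its unramified factors are those of the base change of $\pi$ to $\GL_n(\A_E)$ twisted by $\chi$. It is self-dual, with root number $\epsilon(\pi)=\pm1$.

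The representation $\pi_\infty$ of the compact group $G(\R)\subset\GL_n(\C)$ has a highest weight $\lambda$. We call $\lambda$ \emph{polynomial} if $\lambda_1\geq\dots\geq\lambda_n\geq0$, and put $|\lambda|=\sum\lambda_i$. The archimedean parameter of $\pi\times\chi$ is $\bigoplus_i(z/\bar z)^{a_i}$ with $a_i=\lambda_i+n-i+\frac12$, so the condition says that all $a_i$ are positive.

Fix an odd prime $p=\p\pb$ that splits in $E$. Identify $G(\Q_p)$ with $\GL_n(E_\p)=\GL_n(\Q_p)$ and put $K_k=1+p^kM_n(\Z_p)$ for $k\geq1$. Fix any compact open subgroup $K^p=\prod_{v\ne p}K_v$ of $G(\A_f^p)$. Let $S$ be a finite set of primes different from $p$, containing $2$ and the primes other than $p$ at which $E$ or $\chi$ ramifies. We also require that for $v\notin S\cup\{p\}$ the lattice $\cO_{E,v}^n$ is self-dual with stabilizer $K_v$.

Let $\cP$ be the set of isomorphism classes of automorphic representations of polynomial weight with a $K^p$-fixed vector. Let $\cA[\pi]$ be the space of $K^p$-invariant forms in the $\pi$-isotypic component. For $Z\subset\cP$ we count the forms in a basis:
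\[
\cN(Z;k,D)=\sum_{\pi\in Z,\ |\lambda|\leq D}\dim\cA[\pi]^{K_k}.
\]
With $T=p^k(D+1)$, the size of the whole family is $\cN(\cP;k,D)\asymp T^d$; see \eqref{eq:total}. Put
\begin{gather*}
\cP^+=\{\pi\in\cP:\epsilon(\pi)=1\},\qquad
\cP^{\rm exc}=\{\pi\in\cP^+:L(\tfrac12,\pi\times\chi)=0\},\\
\cP^{\rm temp}=\{\pi\in\cP:\pi_v\text{ is tempered for all }v\in S\}.
\end{gather*}

\begin{theorem}\label{thm:main}
Uniformly for $k\geq1$ and $D\geq0$, we have
\begin{equation}\label{eq:main}
\cN(\cP^{\rm exc}\cap\cP^{\rm temp};k,D)\ll T^{d-1}.
\end{equation}
Suppose that $\cP^+$ is non-empty, as it is for all sufficiently small $K^p$. Then, as $T=p^k(D+1)\to\infty$, we have $\cN(\cP^+;k,D)\gg T^d$ and
\begin{equation}\label{eq:hundred}
\frac{\cN(\{\pi\in\cP^+:L(\frac12,\pi\times\chi)\neq0\};k,D)}{\cN(\cP^+;k,D)}\longrightarrow1 .
\end{equation}
\end{theorem}

Fixing $D$ gives the level aspect. In the weight aspect the prime $p$ is only auxiliary, and we can count representations instead of forms.

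\begin{theorem}\label{thm:weight}
Let $K\subset G(\A_f)$ be any compact open subgroup. In a decomposition of $L^2(G(\Q)\backslash G(\A))$, consider the irreducible summands with a $K$-fixed vector and polynomial weight $|\lambda|\leq D$. Their number is $\asymp D^{n(n+1)/2}$ as $D\to\infty$. At most $O(D^{n(n+1)/2-1/2})$ of them are tempered, have root number $+1$, and satisfy $L(\frac12,\pi\times\chi)=0$.
\end{theorem}

For $n=1$ the bound \eqref{eq:main} allows only finitely many exceptions, as in the theorems of Greenberg and Rohrlich. For $n\geq2$ one does not expect finiteness, because an endoscopic $L$-function can be a product of two factors with root number $-1$.

\begin{remark}
The method needs the exponents $a_i$ to have one sign, and it needs the level to grow at a fixed split prime. In particular, it does not apply to the Maass forms of prime level in \cite{WW}. Our proof gives no value for the implied constants.
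\end{remark}

\subsection{Theta lifts}\label{ss:introtheta}
By the Rallis inner product formula, the central value governs the theta lift from $G$ to a unitary group $\U(W)$ of the same size. For polynomial weights the relevant spaces $W$ are definite. They form a finite set, which we call the admissible spaces (\S\,\ref{ss:weil}). The next theorem says that the local obstructions to lifting are almost the only ones.

\begin{theorem}\label{thm:theta}
Let $W$ be admissible. Let $\mathcal B_W$ be the set of $\pi\in\cP^{\rm temp}$ such that every local component of $\pi$ lifts to $W$, but the global theta lift of $\pi$ to $W$ is zero. Then $\cN(\mathcal B_W;k,D)\ll T^{d-1}$.
\end{theorem}

\subsection{Difficulties in higher rank}
First, the arguments of \cite{Ro,Hs} work with one form and its twists. For a single form in large rank, even the first moment over its anticyclotomic twists is beyond present analytic methods. We must therefore vary the form, and the relevant Iwasawa algebra is not commutative.

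Second, Iwasawa theory shows only that the density of the vanishing forms is a multiple of $1/h$, where $h$ is a class number. A positive proportion of non-vanishing does not force this multiple to be zero.

Finally, at a general tame level both root numbers occur. Forced and accidental vanishing have to be separated without losing the power saving.

\subsection{Outline of the proof}
We first show that the theta kernel is a bounded $p$-adic measure whose moments are the theta lifts in all polynomial weights. The forms with vanishing lift are therefore annihilated by a module over the Iwasawa algebra of $K_1$. In weight zero their density lies in $\frac1h\Z$.

We then twist by the anticyclotomic characters of $p$-power order. The twists of the vanishing set generate a Boolean algebra in which all densities lie in $\frac1h\Z$, so this algebra is finite modulo null sets. The group of twists is divisible, so it acts trivially. Hence almost every form with vanishing lift has vanishing lift after \emph{every} twist.

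A second moment estimate shows that such forms are rare once the local obstructions are absent. Averaged over twists, the Gram operator of the theta lift is close in Hilbert--Schmidt norm to an explicit Hecke operator, which is almost invertible. Thus the relevant quotient module has rank zero, and a Hilbert function bound gives the saving in all levels and weights at once.

The first step builds on the theta measures of Finis \cite{Fi} and Bannai--Kobayashi \cite{BK}. For $p$-adic families of unitary theta lifts, see also Harris--Li--Skinner \cite{HLS} and Lee \cite{Lee}. Counting automorphic forms by Iwasawa ranks goes back to Harris \cite{Ha} and Calegari--Emerton \cite{CE}. The twisting argument and its combination with a second moment appear to be new.

\subsection{Plan of this paper}
\S\,\ref{s:prelim} collects facts on theta lifts and Iwasawa modules. \S\,\ref{s:measure} constructs the theta measure, and \S\,\ref{s:moment} estimates the twisted second moment. \S\,\ref{s:twist} proves the invariance under twisting. The theorems are deduced in \S\,\ref{s:proof}.

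\subsection{Notation}
We give $[G]=G(\Q)\backslash G(\A)$ and similar quotients their probability measures. Each $K_v$ has volume one, and $R$ denotes right translation. Implied constants may depend on all fixed data, but never on $k$ or $D$. Put
\[
X=G(\Q)\backslash G(\A_f)/K^p,\qquad X_k=X/K_k,\qquad h=|X_1|.
\]
The group $G(\Q)$ is discrete in $G(\A_f)$ and $K_1$ is torsion-free, so $K_1$ acts freely on $X$. The matrix coefficients of the polynomial representations with $|\lambda|\le D$ span the polynomials of degree at most $D$ on $M_n(\C)$. Hence
\begin{equation}\label{eq:total}
\cN(\cP;k,D)=|X_k|\binom{D+d}{d},\qquad |X_k|=hp^{(k-1)d}.
\end{equation}
By weak approximation, each point of $X_k$ has a representative in $G(\A_f^p)$.

\section{Preliminaries}\label{s:prelim}

\subsection{The Weil representation}\label{ss:weil}
Let $\psi$ be the standard character of $\Q\backslash\A$. Let $W$ be a definite skew-Hermitian space of dimension $n$ over $E$, and put $H=\U(W)$. The space $\WW=V\otimes_EW$ has a symplectic form $\sy$ over $\Q$. A basis of $W$ identifies $\WW$ with $M_n(E)$, on which $G$ acts by left multiplication.

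Let $\rho$ be the Heisenberg representation of $\WW(\A)$, so that $\rho(w)\rho(w')=\psi(\frac12\sy(w,w'))\rho(w+w')$. The Weil representation $\omega$ of $G(\A)\times H(\A)$, with both splittings defined by $\chi$, acts on the same space \cite{HKS}. We write $\omega^p$ for its component at the finite primes other than $p$. The theta functional $\theta$ is invariant under the rational points of the Heisenberg and symplectic groups. By Poisson summation it can be normalized so that
\begin{equation}\label{eq:poisson}
\theta(\Phi)\overline{\theta(\Phi')}=\sum_{w\in\WW}\langle\rho(w)\Phi,\Phi'\rangle .
\end{equation}
The theta lift of an automorphic form $\varphi$ is the function
\[
\theta(\varphi,\Phi)(y)=\int_{[G]}\varphi(g)\,\theta(\omega(g,y)\Phi)\dd g,\qquad y\in H(\A).
\]

For one of the two definite signatures, $\omega_\infty$ has the following Fock model \cite{KV}. Its finite vectors are the polynomials $P$ on $M_n(\C)$, and $\omega(g)P(z)=P(g^{-1}z)$ for $g\in G(\R)$. The group $H(\R)$ acts on the unit vector $1$ by a character. Moreover
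\[
\rho(w)1=e^{-(w,w)/2}e^{(\,\cdot\,,w)},
\]
where $(\ ,\ )$ is a positive definite Hermitian form, linear in the first variable. We call $W$ \emph{admissible} if it has this signature and its local invariants $\epsilon(W_v)\in\{\pm1\}$ equal $1$ at all primes $v\notin S$. There are finitely many admissible spaces, and $W$ always denotes one of them.

At $p$ we use the polarization by $\XX=\WW_\p=M_n(\Q_p)$ and $\YY=\WW_{\pb}$. Let $\XX_0=M_n(\Z_p)$, and let $\YY_0\subset\YY$ be the dual lattice. Then $\omega_p=C_c^\infty(\XX)$, with
\begin{equation}\label{eq:schr}
\rho(a+b)\Phi(z)=\psi_p\big(\sy(z,b)+\tfrac12\sy(a,b)\big)\Phi(z+a),\qquad a\in\XX,\ b\in\YY .
\end{equation}
Up to characters, $G(\Q_p)$ and $H(\Q_p)$ act by left and right multiplication of the variable. Fix $k_0\geq1$ such that the character of $G(\Q_p)$ is trivial on $K_{k_0}$. The other split primes have similar models.

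For $g\in G(\A_f^p)$ put $\sd(g)=[\mathcal V+g\mathcal V:\mathcal V]$, where $\mathcal V=\prod_{v\ne p}\cO_{E,v}^n$. The matrix coefficients of $\omega_v$ are $O(\sd(g)^{-n/2})$. For $v\notin S\cup\{p\}$, the coefficient of the unramified unit vector has absolute value exactly $\sd(g)^{-n/2}$. Macdonald's volume formula gives, uniformly in $v\neq p$,
\begin{equation}\label{eq:vol}
\operatorname{vol}(K_vgK_v)\ll\sd(g)^{n-1}.
\end{equation}

\subsection{Root numbers and theta lifts}
An irreducible representation $\sigma$ of $G(\Q_v)$ \emph{lifts} to $W_v$ if $\omega_v\otimes\sigma$ has a non-zero $G(\Q_v)$-invariant functional. We use three known facts. A survey of them is given in \cite{CLi}.

\smallskip
\noindent\textbf{(T1)} (Rallis inner product formula \cite{Li,Ya}; see also \cite[\S\,1]{GQT}.) Let $\varphi$ lie in an irreducible automorphic representation $\pi$. Then $\|\theta(\varphi,\Phi)\|^2$ is a constant times the value at $s=0$ of the doubling zeta integral formed from $\Phi$ and the matrix coefficient $\langle R(g)\varphi,\varphi\rangle$. This integral is $L(s+\frac12,\pi\times\chi)$ times a function holomorphic at $s=0$. In particular, all lifts of $\pi$ vanish if $L(\frac12,\pi\times\chi)=0$.

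\smallskip
\noindent\textbf{(T2)} (Epsilon dichotomy \cite{HKS}, \cite[Theorem~11.1]{GI}, \cite{Pa}.) There are constants $c_v$, depending only on $V,\chi,\psi$, with $c_v=1$ for $v\notin S\cup\{p,\infty\}$ and $\prod_vc_v=1$, which have the following property. At a finite place, $\sigma$ lifts to $W_v$ if and only if
\begin{equation}\label{eq:dich}
\epsilon(W_v)=c_v\,\sigma(-1)\,\epsilon(\tfrac12,\sigma\times\chi_v,\psi_v).
\end{equation}
At a split place this always holds. At the real place it holds whenever $\sigma$ lifts. By the classification of Hermitian spaces, a representation $\pi\in\cP$ therefore has root number $+1$ if and only if all its local components lift to some admissible $W$.

\smallskip
\noindent\textbf{(T3)} (\cite{LR}, \cite[\S\,3]{HKS}, \cite{Ya}.) Let $v$ be a non-split prime and let $\sigma$ be tempered. The integral
\begin{equation}\label{eq:zeta}
\int_{G(\Q_v)}\langle\omega(g)\Phi,\Phi'\rangle\langle\sigma(g)u,u'\rangle\dd g
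\end{equation}
converges absolutely. It is not identically zero if and only if $\sigma$ lifts to $W_v$. Moreover, the $\gamma$-factor and the $\epsilon$-factor of $\sigma\times\chi_v$ agree at $\frac12$.

\smallskip
We call $\pi\in\cP$ \emph{$W$-compatible} if, at every non-split $v\in S$, its local component satisfies \eqref{eq:dich} with the $\epsilon$-factor replaced by the $\gamma$-factor. For $\pi\in\cP^{\rm temp}$ this says that these components lift to $W$.

\begin{lemma}\label{lem:constr}
The set of $W$-compatible $\pi$ is a finite union of sets of the form
\begin{equation}\label{eq:stratum}
\{\pi\in\cP:z_1(\pi)=\dots=z_r(\pi)=0,\ t(\pi)\neq0\},
\end{equation}
where $z_i$ and $t$ are central elements of the Hecke algebra of level $\prod_{v\in S}K_v$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a subquotient of the representation induced from $\tau_1|\cdot|^{s_1}\otimes\dots\otimes\tau_m|\cdot|^{s_m}\otimes\sigma_0$, with fixed supercuspidal $\tau_i$ and $\sigma_0$. The $\gamma$-factor is multiplicative \cite{LR}. Hence $\gamma(s,\sigma\times\chi_v,\psi_v)$ is a quotient of Laurent polynomials in $v^{-s}$ whose coefficients are regular functions on the torus of parameters $(s_i)$. The level sets of its value at $s=\frac12$ are therefore constructible in this torus, and $\sigma(-1)$ is constant there.

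By Chevalley's theorem, the images of these sets in the variety of cuspidal supports are constructible. Only finitely many components of this variety support representations with $K_v$-fixed vectors. The regular functions on them are given by the Bernstein centre \cite{Be}.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\Sigma$ be a finite set of non-split primes. There are $c>0$ and finitely many $K_\Sigma$-fixed vectors $\Phi_i\in\omega_\Sigma$ with the following property. Put $f_i(g)=\langle\omega(g)\Phi_i,\Phi_i\rangle$. For every sufficiently large compact bi-$K_\Sigma$-invariant set $\cC_\Sigma\subset G(\Q_\Sigma)$,
\[
\sum_i\|\sigma(f_i\one_{\cC_\Sigma})u\|^2\geq c\|u\|^2
\]
for all irreducible tempered $\sigma$ that lift to $W$ and all $u\in\sigma^{K_\Sigma}$.
\end{lemma}

\begin{proof}
The tempered representations with a $K_\Sigma$-fixed vector are the summands of finitely many families $\operatorname{Ind}(\tau\otimes\xi)$ \cite{Wa}. Here $\tau$ is square-integrable and $\xi$ runs over a compact torus of unitary unramified characters. By (T3) and multiplicativity, the sign \eqref{eq:dich} is the same for all summands of one induced representation and is continuous in $\xi$. Hence the $K_\Sigma$-fixed unit vectors $u$ in those induced representations $\sigma$ whose summands lift form a compact space.

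For each such $u$ there is a $K_\Sigma$-fixed $\Phi$ whose coefficient $f$ satisfies $\sigma(f)u\ne0$. Otherwise, polarization and averaging over $K_\Sigma$ show that \eqref{eq:zeta} vanishes for $u'=u$ and all $\Phi,\Phi'$. It then vanishes on the subrepresentation generated by $u$, contrary to (T3).

The matrix coefficients of $K_\Sigma$-fixed unit vectors in tempered representations are bounded by a constant times Harish-Chandra's function. By \eqref{eq:vol}, the integrals $\sigma(f)u$ therefore converge uniformly in $(\sigma,u)$, and they are continuous. The lemma follows by compactness.
\end{proof}

\subsection{The non-tempered spectrum}

\begin{lemma}\label{lem:nontemp}
Let $S'\supset S$ be a finite set of primes not containing $p$. The set $Z$ of $\pi\in\cP$ that are non-tempered at some $v\in S'$ satisfies $\cN(Z;k,D)=o(T^d)$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $\kappa_D$ be the character of $G(\R)$ on the polynomials of degree at most $D$ on $M_n(\C)$. Its generating function is $(1-x)^{-1}\det(1-x\gamma^{-1})^{-n}$. For $\gamma\neq1$ all poles have order at most $d$, so
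\begin{equation}\label{eq:char}
\kappa_D(\gamma)\ll_\gamma(D+1)^{d-1}.
\end{equation}

Let $f\in C_c^\infty(G(\Q_{S'}))$. Consider its trace on the forms of polynomial weight $|\lambda|\leq D$ that are fixed by $K_k$ and by $K_v$ for $v\notin S'\cup\{p\}$. Only the elements $\gamma$ of a fixed finite subset of $G(\Q)$ contribute to the kernel on a fixed compact fundamental set. For large $k$ only $\gamma=1$ contributes. By \eqref{eq:char}, the trace is $(f(1)+o(1))\cN(\cP;k,D)$.

Sauvageot's density principle \cite{Sa} (see \cite[Theorem~2.1]{FLM}, and \cite{Ta} for a complement to the proof) supplies, for each $\eps>0$, a function $f$ with the following properties. We have $f(1)<\eps$, the trace of $f$ is non-negative on every irreducible unitary representation, and it is at least $1$ on the non-tempered ones with a $K_{S'}$-fixed vector. Since $\dim\sigma^{K_{S'}}$ is bounded independently of $\sigma$, the lemma follows.
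\end{proof}

\subsection{Iwasawa modules}
Let $\breve\Q_p$ be the completion of the maximal unramified extension of $\Q_p$. We identify $\C$ with an algebraic closure of $\breve\Q_p$, in such a way that the place induced on $E$ is $\p$. A \emph{coefficient field} $\LL$ is a finite extension of $\breve\Q_p$. Any finite set of complex numbers lies in one, and we enlarge $\LL$ when needed.

Let $\cO$ be the ring of integers of $\LL$ and $\mathbb F$ its residue field, which is algebraically closed. The group $K_1$ is uniform of dimension $d$, with generators $g_{ij}=1+pE_{ij}$. We use Lazard's description of its Iwasawa algebra \cite[Chapter~7]{DDMS}. If $\mathfrak m$ is the augmentation ideal of $\mathbb F[[K_1]]$, then $\mathfrak m^J$ is topologically spanned by the ordered monomials in the $g_{ij}-1$ of degree at least $J$. The associated graded ring is a polynomial ring in $d$ variables. The ring $\Lambda=\cO[[K_1]][1/p]$ is a Noetherian domain, so finitely generated $\Lambda$-modules have a rank.

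The bounded $\LL$-valued measures on $X$ form a free right $\Lambda$-module $M$ of rank $h$. The group $G(\Q_p)$ and the Hecke operators away from $p$ act on $M$ by duality. Let $\Pol(k,D)$ be the space of functions $f$ on $X$ such that, for every $x$, the function $\kappa\mapsto f(x\kappa)$ on $K_k$ is a polynomial of degree at most $D$. For a submodule $N\subset M$, let $N^\perp$ be its annihilator in the union of these spaces.

The second part of the next lemma is Harris's theorem \cite{Ha}. We adapt the proof in \cite{BLLS} so as to include the weight.

\begin{lemma}\label{lem:harris}
\textup{(1)} Let $0\neq t\in\Lambda$. The functions on $K_1$ that are polynomial of degree at most $D$ on each coset of $K_k$ and are annihilated by $t\Lambda$ form a space of dimension $O(T^{d-1})$.

\textup{(2)} If $M/N$ has rank $r$, then $\dim\big(N^\perp\cap\Pol(k,0)\big)=\frac rh|X_k|+O(p^{k(d-1)})$.

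\textup{(3)} If $r=0$, then $\dim\big(N^\perp\cap\Pol(k,D)\big)\ll T^{d-1}$.
\end{lemma}

\begin{proof}
(1) Let $U$ be the lattice of all $\cO$-valued functions on $K_1$ that are polynomial of degree at most $D$ on each coset. Let $\bar U$ be its reduction, which is a space of $\mathbb F$-valued functions. The element $g=g_{ij}^{p^{k-1}}$ preserves each coset. If $i\neq j$, then $(R(g)-1)^{D+1}=0$ on $U$. If $i=j$, then $\prod_{l=0}^D(R(g)-a^l)=0$ on $U$, where $a=(1+p)^{p^{k-1}}$. In both cases $(g_{ij}-1)^{p^{k-1}(D+1)}$ annihilates $\bar U$. Hence $\mathfrak m^J$ annihilates $\bar U$ for $J=dp^{k-1}(D+1)$.

Scale $t$ so that it is integral with non-zero reduction $\bar t$. The space in question is defined over $\LL$. The reduction of its unit ball has the same dimension and is annihilated by $\bar t\,\mathbb F[[K_1]]+\mathfrak m^J$. In the graded ring, the codimension of this right ideal is at most the number of monomials of degree less than $J$ that are not divisible by the leading monomial of $\operatorname{gr}\bar t$. This is $O(J^{d-1})$.

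(3) For a point $x$ in each of the $h$ orbits of $K_1$, there is $t\neq0$ with $\delta_xt\in N$. Apply (1) on each orbit.

(2) For a finitely generated module $N'$, let $e_k(N')$ be the dimension of its $K_k$-coinvariants. A torsion module is a quotient of a finite sum of modules $\Lambda/t\Lambda$, so it has $e_k\ll p^{k(d-1)}$ by (1). A module of rank $r'$ contains $\Lambda^{r'}$ with torsion quotient, so it has $e_k\leq r'[K_1:K_k]+O(p^{k(d-1)})$. Apply this to $N$ and to $M/N$, and use $|X_k|\leq e_k(N)+e_k(M/N)$. The dimension in (2) is $e_k(M/N)$.
\end{proof}

\section{The theta measure}\label{s:measure}

\subsection{Theta functions on an ordinary abelian variety}
For $\Phi\in\omega^p$, define a distribution $m_\Phi$ on $\XX_0$ by
\[
m_\Phi(\Phi_p)=\theta(1\otimes\Phi\otimes\Phi_p),\qquad\Phi_p\in C^\infty(\XX_0).
\]
Our identification of fields makes $\XX_0$ a subset of $M_n(\C)$.

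\begin{proposition}\label{prop:measure}
The distribution $m_\Phi$ is a bounded measure with values in a coefficient field. If $\Phi\ne0$, its support is $\XX_0$. There is a constant $\Omega\neq0$ such that, for every homogeneous polynomial $P$ and all $\Phi$ and $\Phi_p$,
\begin{equation}\label{eq:moments}
\theta(P\otimes\Phi\otimes\Phi_p)=\Omega^{\deg P}\int_{\XX_0}P\,\Phi_p\dd m_\Phi .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathfrak t$ be $\WW\otimes\R=M_n(\C)$ with the conjugate complex structure. For a vector $\Phi_f$ at the finite places, put
\[
\vartheta(w;\Phi_f)=\theta\big(e^{(\,\cdot\,,w)}\otimes\Phi_f\big).
\]
This is holomorphic on $\mathfrak t$. The invariance of $\theta$ gives
\begin{equation}\label{eq:transl}
e^{-(l,w)-(l,l)/2}\,\vartheta(w+l;\Phi_f)=\vartheta(w;\rho_f(-l)\Phi_f),\qquad l\in\WW .
\end{equation}
Since $\rho_f$ is irreducible, it follows that $\Phi_f\mapsto\vartheta(\,\cdot\,;\Phi_f)$ is injective.

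\emph{Step 1: integral models.}
Choose an $\cO_E$-lattice $\fL\subset\WW$ with $\sy(\fL,\fL)\subset2\Z$ and $\fL_p=\XX_0\oplus\YY_0$, so small that its completion away from $p$ fixes $\Phi$ under $\rho$. Put
\[
A=\mathfrak t/\fL,\qquad A_k=\mathfrak t/\p^k\fL,\qquad B_k=\mathfrak t/\p^k\pb^{-k}\fL .
\]
As $p$ is odd, $\sy$ takes even integer values on all these lattices. The factor of automorphy $e^{(l,w)+(l,l)/2}$ therefore defines a symmetric line bundle $\mathscr L$ on each of these abelian varieties, trivialized at the origin \cite[\S\,2]{Mu}. These bundles are compatible with pull-back along $A_k\to A$ and $A_k\to B_k$. If $\Phi_p$ is periodic modulo $p^k\XX_0$, then $\vartheta(\,\cdot\,;\Phi\otimes\Phi_p)$ is a section of $\mathscr L$ on $A_k$ by \eqref{eq:transl}. For $\Phi_p=\one_{\XX_0}$ it is a section on $A$.

The variety $A$ is isogenous to a power of a CM elliptic curve. After enlarging $\LL$, it extends with its $\cO_E$-action and its rigidified bundle to an abelian scheme over $\cO$ \cite{ST}. The same $\cO$ serves for all $A_k$ and $B_k$, since they are obtained from $A$ by tensoring with fractional ideals. The bundle on $B_k$ is the only symmetric bundle that pulls back to the bundle on $A_k$, because the isogeny has odd degree. Hence it descends to $\LL$, and it extends uniquely over $\cO$ as a rigidified bundle. We keep the same names for these models.

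An element $a\in\cO_E$ acts on $\mathfrak t$ by $\bar a$. Therefore $A[\p^\infty]$ is \'etale, and $A_k\to A$ induces an isomorphism of formal groups. The polarization has degree prime to $p$, so $A[\pb^\infty]$ is the Cartier dual of $A[\p^\infty]$. The residue field is algebraically closed, so the kernel
\[
C_k=\ker(A_k\to B_k)=A_k[\pb^k]\cong A[\pb^k]
\]
is a diagonalizable group scheme over $\cO$. Its complex points are $p^{-k}\YY_0/\YY_0$, and its character group is $\XX_0/p^k\XX_0$.

\emph{Step 2: boundedness.}
The bundle on $A_k$ comes from $B_k$, so $C_k$ acts on the $\cO$-module $H^0(A_k,\mathscr L)$. As $C_k$ is diagonalizable, this module is the direct sum of its weight spaces. On the generic fibre the action is given by \eqref{eq:transl}. By \eqref{eq:schr}, the weight components of $\vartheta(\,\cdot\,;\Phi\otimes\one_{\XX_0})$ are the sections
\[
\vartheta(\,\cdot\,;\Phi\otimes\one_{a+p^k\XX_0}),\qquad a\in\XX_0/p^k\XX_0 .
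\]
After enlarging $\LL$ and scaling $\Phi$, the first section is integral on $A$. Then all its components are integral, for every $k$. Evaluating at the origin gives $m_\Phi(a+p^k\XX_0)\in\cO$.

\emph{Step 3: the formal expansion.}
The formal group $\hat A$ is a formal torus with character group $\XX_0$, and its coordinate ring is the inverse limit of those of the $C_k$. Write $q^x$ for the character attached to $x\in\XX_0$, with the sign chosen so that the component indexed by $a$ has weight $q^a$.

Translating the rigidification at the origin by $C_k$ trivializes $\mathscr L$ on $C_k$. These trivializations are compatible as $k$ varies, since on the generic fibre they all come from \eqref{eq:transl}. They define a trivialization $\mathsf e$ of $\mathscr L$ on $\hat A$. A section $s$ of weight $q^a$ restricts to $s(0)q^a\mathsf e$ on $C_k$. Summing over the weights and letting $k$ grow, we obtain
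\[
\vartheta(\,\cdot\,;\Phi\otimes\Phi_p)=\mathsf e\int\Phi_p(x)\,q^x\dd m_\Phi(x)\qquad\text{on }\hat A .
\]
Now pass to Taylor series in the linear coordinates of $\mathfrak t$. We have $q^x=e^{\ell_x(w)}$, where $x\mapsto\ell_x$ extends to an isomorphism $\XX_0\otimes_{\Z_p}\C\to\mathfrak t^*$. The trivialization $\mathsf e$ becomes a formal power series $u$ with $u(0)=1$. Thus
\begin{equation}\label{eq:taylor}
\vartheta(w;\Phi\otimes\Phi_p)=u(w)\int\Phi_p(x)\,e^{\ell_x(w)}\dd m_\Phi(x).
\end{equation}

\emph{Step 4: the determination of $u$ and $\ell$.}
Let $\Phi\neq0$. By \eqref{eq:taylor} and the injectivity of $\vartheta$, the measure $m_\Phi$ has full support. Hence \eqref{eq:taylor}, for one such $\Phi$ and all $\Phi_p$, determines $u(w)e^{\ell_x(w)}$ for every $x$. So it determines $u$ and $\ell$. Since any two vectors $\Phi$ admit a common lattice $\fL$, the pair $(u,\ell)$ is independent of $\Phi$ and $\fL$.

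Let $g\in\U(\WW)(\Q)$ preserve $\XX_0$. Up to scalars, its Weil operators act by substitution in the Fock model and on $C_c^\infty(\XX)$, and their product over all places preserves $\theta$. Hence
\[
\vartheta\big(gw;\omega^p(g)\Phi\otimes(\Phi_p\circ g^{-1})\big)=c_g\,\vartheta(w;\Phi\otimes\Phi_p)
\]
for a constant $c_g\neq0$. By the uniqueness just proved, $u(gw)=u(w)$ and $\ell_{gx}(gw)=\ell_x(w)$.

By weak approximation these $g$ are Zariski dense in $\U(\WW)(\C)=\GL_d(\C)$. Therefore $u=1$, and Schur's lemma gives $\ell_x(w)=\Omega\,(x,w)$ with $\Omega\neq0$. Comparing homogeneous terms in \eqref{eq:taylor} proves \eqref{eq:moments} for $P=(\,\cdot\,,w)^j$. These polynomials span all homogeneous polynomials.
\end{proof}

\subsection{Measures on the space of automorphic forms}
Let $\Phi\in\omega^p$ be fixed by $K^p$. For $x\in G(\A_f)$ and $l\geq k_0$, put
\[
\mu_\Phi(xK_l)=\theta\big(\omega(x)(1\otimes\Phi\otimes\one_{K_l})\big).
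\]
This is a distribution on $X$. For $x\in G(\A_f^p)$, its restriction to $xK_{k_0}$ is the restriction of $m_{\omega(x)\Phi}$ to $K_{k_0}$. Finitely many such sets cover $X$, so $\mu_\Phi\in M$ for a suitable $\LL$. It is non-zero if $\Phi\neq0$.

Let $\fF$ be a finite set of such vectors, fixed by a compact open subgroup $K_H^p\subset H(\A_f^p)$. Let the elements $y_j\in H(\A_f^p)$ represent the finite set $H(\Q)\backslash H(\A_f)/K_H^pH(\Q_p)$. We define $N_\fF\subset M$ to be the submodule generated by the measures $\mu_{\omega(y_j)\Phi}$, with $\Phi\in\fF$, and by all their translates under $G(\Q_p)$ and under the Hecke operators away from $p$.

For $\varphi\in\cA[\pi]$, the function $\varphi(g_\infty,x)$ extends to a homogeneous polynomial of degree $|\lambda|$ in $g_\infty\in M_n(\C)$. Put
\[
\varphi^\natural(x)=\varphi(x_p,x),\qquad U_\pi=\{\varphi^\natural:\varphi\in\cA[\pi]\},
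\]
where $x_p\in\GL_n(\Q_p)\subset M_n(\C)$. Then $\varphi^\natural$ is a function on $X$. It lies in $\Pol(k,|\lambda|)$ if $\varphi$ is fixed by $K_k$. The map $\varphi\mapsto\varphi^\natural$ is injective on $\bigoplus_\pi\cA[\pi]$, because each $K_k$ is Zariski dense. It commutes with the Hecke operators away from $p$, and $U_\pi$ is stable under $G(\Q_p)$.

Let $\cP_0\subset\cP$ consist of the representations with $\lambda=0$. For $Z\subset\cP_0$ put $\cA_Z=\bigoplus_{\pi\in Z}\cA[\pi]\subset C^\infty(X)$.

\begin{proposition}\label{prop:module}
\textup{(1)} If the global lift of $\pi\in\cP$ to $W$ vanishes, then $U_\pi\subset N_\fF^\perp$.

\textup{(2)} There is a subset $Z_\fF\subset\cP_0$ such that $N_\fF^\perp\cap C^\infty(X)=\cA_{Z_\fF}$. Every $\varphi$ in this space satisfies $\theta(\varphi,1\otimes\Phi\otimes\one_{K_k})=0$ for all $\Phi\in\fF$ and $k\geq1$.
\end{proposition}

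\begin{proof}
(1) Let $\varphi\in\cA[\pi]$ be fixed by $K_k$ with $k\geq k_0$, and let the elements $x_i\in G(\A_f^p)$ represent $X_k$. Let $P_\lambda$ be $\dim\pi_\infty$ times the character of $\pi_\infty$, viewed as a polynomial on $M_n(\C)$. Schur orthogonality gives $\int_{G(\R)}\varphi(g,x_i)P_\lambda(g^{-1}z)\dd g=\varphi(z,x_i)$. By \eqref{eq:moments},
\begin{align*}
|X_k|\,\theta(\varphi,P_\lambda\otimes\Phi\otimes\one_{K_k})(1)
&=\sum_i\theta\big(\varphi(\,\cdot\,,x_i)\otimes\omega(x_i)\Phi\otimes\one_{K_k}\big)\\
&=\Omega^{|\lambda|}\sum_i\int_{K_k}\varphi(\kappa,x_i)\dd m_{\omega(x_i)\Phi}(\kappa)
=\Omega^{|\lambda|}\mu_\Phi(\varphi^\natural).
\end{align*}
So every $\mu_\Phi$ annihilates $U_\pi$. The assertion follows from the stability properties of $U_\pi$.

(2) The translates of the functions $\one_{K_l}$ span $C_c^\infty(\GL_n(\Q_p))$, and this space is stable under $H(\Q_p)$. By the displayed identity with $\lambda=0$ and the choice of the $y_j$, the space $N_\fF^\perp\cap C^\infty(X)$ is the largest Hecke-stable space of functions $\varphi$ such that
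\begin{equation}\label{eq:vanish}
\theta(\varphi,1\otimes\Phi\otimes\Phi_p)=0\qquad\text{for all }\Phi\in\fF,\ \Phi_p\in C_c^\infty(\GL_n(\Q_p)).
\end{equation}
It is stable under $G(\Q_p)$. Hence it is a sum of spaces $\pi^{K^p}$, for irreducible spaces $\pi$ of automorphic forms. By (T1), the validity of \eqref{eq:vanish} on $\pi^{K^p}$ depends only on matrix coefficients, and hence only on the isomorphism class of $\pi$.
\end{proof}

\section{The twisted second moment}\label{s:moment}

Let $E^1$ be the torus of elements of norm one, and let $\mathcal U$ be the maximal compact subgroup of $E^1(\A_f^p)$. The compact group $E^1(\Q)\backslash E^1(\A_f)/\mathcal U$ has an open subgroup that is a quotient of $\Z_p^\times$ by a finite group. Its quotient by torsion is therefore isomorphic to $\Z_p$. Composing with the determinant, we obtain a homomorphism
\[
\nu:G(\A_f)\to\Z_p
\]
that is trivial on $G(\Q)$ and on $K^p$. Let $\Xi$ be the group of characters of finite order of $\Z_p$. It acts on $\cP_0$ by $\pi\mapsto\pi\otimes(\xi\circ\nu)$, which we abbreviate to $\pi\otimes\xi$.

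For $g\in G(\A_f^p)$, write the ideal of $\det g$ as $\fa/\bar\fa$, where $\fa=\fa(g)$ is integral and coprime to $\bar\fa$. Then $\nu(g)$ depends only on $\fa$. If $\nu(g)=0$, then a power of $\det g$ lies in $E^1(\Q)\mathcal U$, and the component at $p$ shows that it lies in $\mathcal U$. Thus the kernel of $\nu$ on $G(\A_f^p)$ is
\[
G^1=\{g\in G(\A_f^p):\fa(g)=(1)\}.
\]

Fix a $K^p$-fixed vector $\Phi\in\omega^p$, and put $f(g)=\langle\omega(g)\Phi,\Phi\rangle$. For $k\geq k_0$ let $\Phi_k=1\otimes\Phi\otimes p^{kd/2}\one_{K_k}$. For $x,x'\in X_k$ define
\[
\mathsf E_k(x,x')=\int_{[H]}\theta(\omega(x,y)\Phi_k)\overline{\theta(\omega(x',y)\Phi_k)}\dd y .
\]
Averaging over twists leads to the operator on $\ell^2(X_k)$ given by
\[
(\mathbf E_k\varphi)(x')=\sum_{\substack{x\in X_k\\\nu(x)-\nu(x')\in\nu(K_k)}}\mathsf E_k(x,x')\varphi(x).
\]
By orthogonality of characters, $\mathbf E_k\varphi=0$ if $\theta((\xi\circ\nu)\varphi,\Phi_k)=0$ for every $\xi\in\Xi$.

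\begin{proposition}\label{prop:moment}
Let $\eps>0$. For every sufficiently large compact bi-$K^p$-invariant set $\cC\subset G(\A_f^p)$,
\[
\limsup_{k\to\infty}\frac1{|X_k|}\big\|\mathbf E_k-R(f\one_{\cC\cap G^1})\big\|_{\rm HS}^2\leq\eps .
\]
\end{proposition}

Fix $\cC$ and an integer $j\geq1$. We call a pair $(x,x')$ \emph{near} if $x=x'gg_p$ for some $g\in\cC$ and $g_p\in K_{k-j}$, and \emph{far} otherwise. We represent $x'$ by an element of a fixed compact set, with $p$-component in $K_1$. Since $G(\Q)$ is discrete, a near pair determines the cosets $gK^p$ and $g_pK_k$ once $k$ is large. Each $x'$ belongs to $O_{\cC,j}(1)$ near pairs.

\subsection{The near pairs}
We insert \eqref{eq:poisson} into $\mathsf E_k$ and average first over $\GL_n(\Z_p)\subset H(\Q_p)$. The remaining components of $y$ may be taken in a fixed compact set.

Put $\phi_\zeta=p^{kd/2}\one_{\zeta+p^k\XX_0}$. The factor at $p$ in the term $w=a+b$ of \eqref{eq:poisson} becomes the average over $\zeta\in\GL_n(\Z/p^k\Z)$ of
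\begin{equation}\label{eq:wigner}
\langle\rho(a+b)\phi_{g'\zeta},\phi_\zeta\rangle
=\one_{(g'-1)\zeta+p^k\XX_0}(a)\,\one_{p^{-k}\YY_0}(b)\,\psi_p\big(\sy(\zeta,b)+\tfrac12\sy(a,b)\big),
\end{equation}
where $g'\in K_{k-j}$ is a $K_1$-conjugate of $g_p$. The first factor on the right depends only on $\zeta$ modulo $p^j$. So the average vanishes unless $a\in p^{k-j}\XX_0$ and $b\in p^{-j}\YY_0$. It is bounded by $1$, and at $w=0$ it equals $\one_{K_k}(g_p)$.

The factor at the other finite primes is bounded and has support in a fixed compact set. Hence only vectors $w\in\p^{k-j}\pb^{-j}\fL'$ contribute, for a fixed $\cO_E$-lattice $\fL'$. The non-zero ones satisfy $(w,w)\gg p^{k-2j}$, and the archimedean factor is $e^{-(w,w)/2}$. Therefore, uniformly over the near pairs,
\[
\mathsf E_k(x'gg_p,x')=f(g)\one_{K_k}(g_p)+o(1)\qquad(k\to\infty).
\]
For large $k$, an element $g\in\cC$ satisfies $\nu(g)\in\nu(K_k)$ only if $g\in G^1$. So the near pairs contribute $o(|X_k|)$ to the squared norm in Proposition~\ref{prop:moment}.

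\subsection{A pointwise bound}
Let $G^\square=\U(V\oplus(-V))$, with its embedding $\iota:G\times G\to G^\square$. Let $\mathbf P$ be the Siegel parabolic that stabilizes the diagonal, and $\delta_{\mathbf P}$ its modulus character. The Weil representation $\omega^\square$ of $G^\square\times H$ acts on Schwartz functions on $\WW(\A)$, and the Levi factor of $\mathbf P$ acts by unitarily normalized linear substitutions. The map that sends $\Phi'\otimes\overline{\Phi''}$ to the function $\langle\rho(\,\cdot\,)\Phi',\Phi''\rangle$ intertwines $\omega\otimes\bar\omega$ with $\omega^\square\circ\iota$, up to a unitary character \cite{Li,HKS}. Put
\[
I(g,\Psi)=\int_{[H]}\sum_{w\in\WW}\omega^\square(g,y)\Psi(w)\dd y .
\]

For $g'=1$, the average of \eqref{eq:wigner} is $\one_{p^k\XX_0}(a)\beta(b)$, where $\beta(b)=\int_{\GL_n(\Z_p)}\psi_p(\sy(\zeta,b))\dd\zeta$ does not depend on $k$. Let $m$ be the central element of the Levi factor at $p$ that acts, up to a unit scalar, by $\Psi(a+b)\mapsto p^{d/2}\Psi(p^{-1}a+b)$. It satisfies $\delta_{\mathbf P}(m)=p^d$. By \eqref{eq:poisson},
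\begin{equation}\label{eq:double}
|\mathsf E_k(x,x')|=p^{-kd/2}\,|I(\iota(x,x')m^k,\Psi)|
\end{equation}
for a Schwartz function $\Psi$ that is \emph{independent of $k$}.

Extend $\delta_{\mathbf P}^{1/2}$ to a function $\sh$ on $G^\square(\A)$ by the Iwasawa decomposition. At the real place we use the maximal compact subgroup $G(\R)\times G(\R)$, and at the unramified primes we use the standard one. Computing Pl\"ucker norms gives $\sh(\iota(g,1))^2\asymp\sd(g)^{-n}$ for $g\in G(\A_f^p)$.

An element of a Siegel set has the form $g=ac$. Here $c$ lies in a fixed compact set, and $a$ is a real diagonal element of the Levi factor whose entries are bounded below. Summing over $w$ trivially gives $|I(g,\Psi)|\ll\sh(g)$, and also $\sh(g)\gg1$. By reduction theory, for every $g\in G^\square(\A)$ there is thus $\gamma\in G^\square(\Q)$ with
\[
|I(g,\Psi)|\ll\sh(\gamma g),\qquad\sh(\gamma g)\gg1 .
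\]
Since $V$ is anisotropic, $G^\square(\Q)=\mathbf P(\Q)\,\iota(G(\Q)\times1)$. Moreover $\sh$ is left invariant under $\mathbf P(\Q)$ and under the elements $\iota(x',x')$.

Put $F_k(g_p)=\sh_p(\iota(g_p,1)m^k)^2$, and note that $F_k\ll p^{O(k)}$. We conclude from \eqref{eq:double} that for all $x,x'\in G(\A_f)$ there is $g=g^pg_p\in x'^{-1}G(\Q)x$ with
\begin{equation}\label{eq:pointwise}
|\mathsf E_k(x,x')|^2\ll p^{-kd}\,\sd(g^p)^{-n}F_k(g_p),\qquad\sd(g^p)\ll p^{Ck},
\end{equation}
where $C$ is a constant.

The function $\sh_p^2$ transforms under $\mathbf P$ by $\delta_{\mathbf P}$, so it defines a finite measure on $(\mathbf P\backslash G^\square)(\Q_p)$. Its restriction to the open orbit $G(\Q_p)$ is $F_0(g)\dd g$. In the Cayley coordinate $(g-1)(g+1)^{-1}$ the element $m$ acts by a scalar. Since $\delta_{\mathbf P}(m)=p^d$, the measure $F_k\dd g$ is the image of $F_0\dd g$ under multiplication of this coordinate by $p^k$. Hence
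\begin{equation}\label{eq:mass}
\int_{G(\Q_p)}F_k\ll1,\qquad\lim_{j\to\infty}\ \sup_{k>j}\int_{G(\Q_p)\smallsetminus K_{k-j}}F_k=0 .
\end{equation}

\subsection{The far pairs}
We need two arithmetic estimates. By \eqref{eq:vol}, the integral of $\sd^{-n}$ over a double coset $K_vgK_v$ is $O(\sd(g)^{-1})$. At a split prime $v$, an element with elementary divisors $v^{e_i}$ has $\sd(g)=v^{\sum|e_i|}$ and determinant of valuation $\sum e_i$. At an inert prime, $\sd(g)$ is a power of $v^2$. Thus every non-trivial double coset in $G^1_v$ has $\sd(g)\geq v^2$ when $v\notin S$. Summing over double cosets gives
\begin{equation}\label{eq:euler}
\int_{G^1_v}\sd^{-n}=1+O(v^{-2})\quad(v\notin S\cup\{p\}),\qquad
\int_{\fa(g)=\fa}\sd^{-n}\ll_\eps\mathrm N\fa^{-1+\eps}.
\end{equation}
We also have $\mathrm N\fa(g)\leq\sd(g)$.

Next, the number of ideals $\fa=\fa(g)$ with $\mathrm N\fa\leq B$ and $\nu(g)$ in a given coset of $\nu(K_k)$ is
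\begin{equation}\label{eq:count}
O(1+Bp^{-k}).
\end{equation}
To see this, write $\fa=\alpha\mathfrak b$, where $\mathfrak b$ lies in a fixed set of ideal class representatives prime to $p$. Then $\alpha$ is a unit at $p$ and $|\alpha|^2\ll B$. It is a primitive vector of the lattice $\mathfrak b^{-1}$, because $\fa$ is coprime to $\bar\fa$. The condition on $\nu$ confines $\alpha/\bar\alpha$ to $O(1)$ classes modulo $\p^k$. Hence $\alpha$ lies in one of $O(1)$ sublattices of index $p^k$. Two non-proportional such vectors in one sublattice make an angle $\gg p^k/B$, and \eqref{eq:count} follows.

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
The kernel of $R(f\one_{\cC\cap G^1})$ vanishes on the far pairs. Fix $x'$. We bound the right side of \eqref{eq:pointwise} by the sum over all $g\in x'^{-1}G(\Q)x$ with $\sd(g^p)\ll p^{Ck}$, and then unfold. Since $\operatorname{vol}(K_k)\asymp p^{-kd}$, we get
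\[
\sum_{\substack{x:\ (x,x')\text{ far}\\\nu(x)-\nu(x')\in\nu(K_k)}}|\mathsf E_k(x,x')|^2
\ll\int\sd(g^p)^{-n}F_k(g_p)\dd g .
\]
The integral is over those $g\notin\cC\times K_{k-j}$ with $\nu(g)\in\nu(K_k)$ and $\mathrm N\fa(g^p)\ll p^{Ck}$. The implied constants do not depend on $\cC$ or $j$.

Let $Y\geq1$. For fixed $g_p$, the value $\nu(g^p)$ lies in one coset of $\nu(K_k)$. By \eqref{eq:mass}, \eqref{eq:euler} and \eqref{eq:count}, the part with $\mathrm N\fa>Y$ is bounded by the dyadic sum
\[
\sum_{Y<B\ll p^{Ck}}B^{-1+\eps'}(1+Bp^{-k})\ll Y^{-1/2}+p^{-k/2},
\]
for a small fixed $\eps'$. On the set $\mathrm N\fa\leq Y$ the function $\sd^{-n}$ is integrable, by \eqref{eq:euler}. By \eqref{eq:mass}, the part with $\mathrm N\fa\leq Y$ therefore tends to zero as $\cC$ and $j$ grow, uniformly in $k$. Choose first $Y$, then $\cC$ and $j$, and let $k\to\infty$. Together with the estimate for the near pairs, this proves the proposition.
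\end{proof}

\subsection{Forms with no non-vanishing twist}
The \emph{density} of $Z\subset\cP_0$ is the limit of $\cN(Z;k,0)/|X_k|$, if it exists. The \emph{upper density} is the upper limit. Put
\[
Z^\flat=\{\pi\in\cP_0:\pi\otimes\xi\in Z\text{ for all }\xi\in\Xi\}.
\]

\begin{proposition}\label{prop:alltwists}
For every $\eps>0$ there is a finite set $\fF$ such that the $W$-compatible members of $Z_\fF^\flat$ have upper density at most $\eps$.
\end{proposition}

\begin{proof}
By \eqref{eq:euler} we can choose a finite set $S'\supset S$, not containing $p$, with
\begin{equation}\label{eq:tail}
\prod_{v\notin S'\cup\{p\}}\int_{G_v^1}\sd^{-n}\leq1+\frac\eps4 .
\end{equation}
Let $\Sigma$ be the set of non-split primes in $S'$, and take $c$ and $\Phi_1,\dots,\Phi_r$ from Lemma~\ref{lem:lower}. We extend each $\Phi_i$ to a vector of $\omega^p$. Outside $S'$ we use the unramified vector. At a split $v\in S'$ we use a $K_v$-fixed unit vector supported on $K_v\subset M_n(\Q_v)$, whose matrix coefficient is $\one_{K_v}$. Let $\fF$ be the resulting set, and write $f_i$ for the coefficients of the extended vectors.

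Let $Z$ be the set of $W$-compatible $\pi\in Z_\fF^\flat$ that are tempered at $S'$. By Lemma~\ref{lem:nontemp} it suffices to bound the upper density of $Z$. For $\pi\in Z$, the component $\pi_\Sigma$ lifts to $W$. At the primes in $S$ this follows from compatibility. At the others it follows from (T2), since all data are unramified.

Let $\Pi_k$ be the orthogonal projection of $\ell^2(X_k)$ onto $\cA_Z^{K_k}$, a Hecke-stable subspace. By Proposition~\ref{prop:module}(2), the operators $\mathbf E_k$ attached to the $\Phi_i$ annihilate its range. Take $\cC$ to be a large product of local sets. Then
\[
R(f_i\one_{\cC\cap G^1})=R(f_{i,\Sigma}\one_{\cC_\Sigma})(1+\mathbf B),
\]
where $1+\mathbf B$ is the Hecke operator at the primes outside $S'$, which does not depend on $i$. For large $k$, the points $x'g$ with $g\in\cC/K^p$ are distinct in $X_k$. So \eqref{eq:tail} gives $\|\mathbf B\|_{\rm HS}^2\leq\frac\eps4|X_k|$.

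By Lemma~\ref{lem:lower} and Proposition~\ref{prop:moment}, for large $\cC$ and then large $k$ we have
\[
c\,\|(1+\mathbf B)\Pi_k\|_{\rm HS}^2\leq\sum_i\|R(f_i\one_{\cC\cap G^1})\Pi_k\|_{\rm HS}^2\leq\frac{c\eps}4|X_k| .
\]
Therefore $\cN(Z;k,0)=\|\Pi_k\|_{\rm HS}^2\leq\big(\|(1+\mathbf B)\Pi_k\|_{\rm HS}+\|\mathbf B\|_{\rm HS}\big)^2\leq\eps|X_k|$.
\end{proof}

\section{Invariance under twisting}\label{s:twist}

We call $Z\subset\cP_0$ \emph{closed} if $\cA_Z=N^\perp\cap C^\infty(X)$ for a submodule $N\subset M$ over some coefficient field. The sets $Z_\fF$ are closed by Proposition~\ref{prop:module}(2).

\begin{proposition}\label{prop:twist}
If $Z$ is closed, then $Z\smallsetminus Z^\flat$ has density zero.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:harris}(2), every closed set has a density in $\frac1h\Z$. Finite intersections of closed sets are closed, since we may add the submodules. Twists of closed sets are closed, since we may multiply the submodule by $\xi^{-1}\circ\nu$. Twisting by a fixed $\xi$ preserves $\cN(\,\cdot\,;k,0)$ for all large $k$.

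Consider the Boolean algebra of subsets of $\cP_0$ generated by the sets $Z\otimes\xi$. By inclusion--exclusion, each of its elements has a density in $\frac1h\Z$. Its quotient by the sets of density zero therefore has at most $h$ atoms, and so is finite. The group $\Xi\cong\Q_p/\Z_p$ acts on this quotient. Being divisible, it has no non-trivial finite quotient, so the action is trivial. Hence $Z$ differs from any finite intersection of its twists by a set of density zero.

It remains to show that $Z^\flat$ is such a finite intersection. Let $N$ define $Z$ over $\LL$. Let $N_j$ be the span of the measures $(\phi\circ\nu)\mu$, where $\mu\in N$ and $\phi$ is any function $\Z_p/p^j\Z_p\to\LL$. This is a $\Lambda$-submodule of $M$ over the same field $\LL$. It defines the intersection of the sets $Z\otimes\xi$ with $\xi^{p^j}=1$. Since $M$ is Noetherian, the increasing sequence $N_j$ stabilizes.
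\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection{Proof of Theorem~\ref{thm:theta}}
Apply Proposition~\ref{prop:alltwists} with $\eps=1/(2h)$. By Proposition~\ref{prop:twist}, the resulting set $\fF$ has the following property:
\begin{equation}\label{eq:small}
\text{the $W$-compatible members of $Z_\fF$ have upper density at most $1/(2h)$.}
\end{equation}

Every $\pi\in\mathcal B_W$ is $W$-compatible. By Lemma~\ref{lem:constr}, it suffices to count those $\pi\in\mathcal B_W$ that lie in one set $\mathcal S$ of the form \eqref{eq:stratum}. Enlarge $\LL$ to contain the coefficients of the $z_i$ and of $t$, and put
\[
N=N_\fF+\sum_iz_iM,\qquad N'=\{\mu\in M:t^j\mu\in N\text{ for some }j\geq0\}.
\]
Both are submodules stable under $t$. Let $\pi\in\mathcal B_W\cap\mathcal S$. By Proposition~\ref{prop:module}(1), the space $U_\pi$ is annihilated by $N$. Since $t$ acts on it by a non-zero scalar, it is also annihilated by $N'$. Hence
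\[
\cN(\mathcal B_W\cap\mathcal S;k,D)\leq\dim\big(N'^\perp\cap\Pol(k,D)\big).
\]
By Lemma~\ref{lem:harris}(3), it is enough to prove that the rank $r'$ of $M/N'$ is zero.

By Lemma~\ref{lem:harris}(2), the space $N'^\perp\cap\Pol(k,0)$ has dimension $(r'/h+o(1))|X_k|$. The operator $t$ acts semisimply on it, and its kernel is $(N'+tM)^\perp\cap\Pol(k,0)$. Since $t$ is injective on $M/N'$, the module $M/(N'+tM)$ has rank zero. So this kernel has dimension $o(|X_k|)$.

The other eigenspaces are annihilated by $N_\fF$ and by the $z_i$, so they lie in $\cA_{Z_\fF\cap\mathcal S}$. Now \eqref{eq:small} gives $r'/h\leq1/(2h)$. As $r'$ is an integer, $r'=0$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\pi\in\cP^{\rm exc}\cap\cP^{\rm temp}$. By (T2), all local components of $\pi$ lift to some admissible $W$. By (T1), the global lift vanishes. Thus $\pi\in\mathcal B_W$, and summing Theorem~\ref{thm:theta} over the finitely many admissible spaces gives \eqref{eq:main}. With Lemma~\ref{lem:nontemp}, we obtain $\cN(\cP^{\rm exc};k,D)=o(T^d)$.

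Suppose next that, for some admissible $W$, the representation $\omega^p$ has a non-zero $K^p$-fixed vector $\Phi$. This holds when $K^p$ is small enough. By (T2) it also holds when $\cP^+$ is non-empty. Take $\fF=\{\Phi\}$, and choose a $K_1$-orbit on which $\mu_\Phi$ is non-zero.

By Lemma~\ref{lem:harris}(1), the functions in $N_\fF^\perp\cap\Pol(k,D)$ supported on this orbit form a space of dimension $O(T^{d-1})$. Since $\dim\Pol(k,D)=\cN(\cP;k,D)$, the codimension of $N_\fF^\perp\cap\Pol(k,D)$ is at least $h^{-1}\cN(\cP;k,D)-O(T^{d-1})$. By Proposition~\ref{prop:module}(1), the representations with non-zero global lift account for at least this many forms. By (T2) they lie in $\cP^+$. Hence $\cN(\cP^+;k,D)\gg T^d$ for large $T$, and \eqref{eq:hundred} follows.\qed

\subsection{Proof of Theorem~\ref{thm:weight}}
Put $e=n(n-1)/2$, and let $V_\lambda$ be the representation of highest weight $\lambda$. There are $O(D^n)$ polynomial weights with $|\lambda|\leq D$, and $\dim V_\lambda\ll D^e$ for each. The $K$-invariant forms embed in a fixed number of copies of $L^2(G(\R))$. So there are $O(\dim V_\lambda)$ summands of weight $\lambda$, and $O(D^{n+e})$ summands in all.

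By \eqref{eq:char}, the $K$-invariant forms of polynomial weight $|\lambda|\leq D$ span a space of dimension $\gg D^d$. Each summand contributes $O(D^e)$ to this dimension, because $\dim\pi_f^K$ is bounded. So there are $\gg D^{d-e}=D^{n+e}$ summands.

Choose an odd split prime $p$ and a subgroup $K^pK_k\subset K$ as in \S\,\ref{ss:family}. The weights with $\dim V_\lambda\leq D^{e-1/2}$ account for $O(D^{n+e-1/2})$ summands. Every other exceptional tempered summand contributes more than $D^{e-1/2}$ to the left side of \eqref{eq:main}. The number of these summands is therefore $O(D^{d-1-e+1/2})=O(D^{n+e-1/2})$. Since $n+e=n(n+1)/2$, the theorem follows.\qed

\end{document}
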